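# Berkovich spaces are locally contractible, and compact ones have finite homotopy type

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $k$ be a complete non-archimedean field, possibly trivially valued. Analytic spaces are those of [B93]. They need not be good, strict, separated or reduced. "Compact" includes "Hausdorff".

The best previous results on their homotopy type assume smoothness, a good model, or algebraicity.

* Berkovich [B99, B04] proved that analytic domains in smooth spaces are locally contractible, and that generic fibres of quasi-compact polystable formal schemes retract onto finite polyhedra.
* Hrushovski and Loeser [HL, Ch. 14] proved both properties for semialgebraic subsets of analytified quasi-projective varieties.
* For arbitrary compact spaces, Abbes–Saito [AS] and Poineau [P] proved that the *connected components* of $\{|f|\ge\varepsilon\}$ vary tamely with $\varepsilon$.

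Analytic singularities need not be algebraizable, so the first two results leave even the local problem open. Temkin [T, §4.3.3] calls the extension of the Hrushovski–Loeser theorem to compact analytic spaces "a widely open conjecture". Ducros and Thuillier [DT] present their recent work on skeleta as a first step towards the homotopy type of general spaces. We prove the following.

**Theorem A.** *Every $k$-analytic space has a basis of contractible open subsets.*

**Theorem B.** *Every compact $k$-analytic space $X$ is homotopy equivalent to a finite simplicial complex.*

*More precisely, let $f_1,\dots,f_m$ be analytic functions on $X$ and put $|f|=(|f_i|)_i:X\to\mathbf R^m$. There are a compact real semialgebraic set $S$ and a continuous map $\iota:S\to X$ such that $|f|\circ\iota$ is semialgebraic and $\iota$ is a homotopy equivalence over $|f|^{-1}(\Pi)$ for every subset $\Pi\subset\mathbf R^m$.*

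By Hardt triviality, for any analytic function $f$ on $X$ there is therefore a finite partition of $\mathbf R_{\ge0}$ into intervals on each of which the inclusions between the sets $\{|f|\ge\varepsilon\}$ are homotopy equivalences. This extends [AS, P] from $\pi_0$ to the whole homotopy type.

**Theorem C.** *Suppose $k$ is nontrivially valued and $X$ is strictly $k$-affinoid. For any $f_1,\dots,f_m\in\mathcal O(X)$, there is a strong deformation retraction $H$ of $X$ onto a subset homeomorphic to a finite polyhedron, such that $|f_i|\circ H_t=|f_i|$ and $H_1\circ H_t=H_1$.*

For general compact $X$ we obtain a homotopy equivalence. We do not claim a deformation retraction onto an embedded polyhedron in that generality.

**Method.** We use the strategy of Ducros's reduced fibre theorem [D19]: solve the problem over one valuation of arbitrary rank, using stability and graded reduction, then spread out and conclude by quasi-compactness of the space of valuations. Ducros controls $\pi_0$ in families this way. We use it, in the form of logical compactness, to control the trees in a family of curves (Lemma 4 and Proposition 6).

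The induction by curve fibrations and finite covers of the base comes from [HL]. There the fibrewise retraction is discontinuous along vertical divisors, and further homotopies repair this. Our main new step, Proposition 5, removes the vertical divisors by a perturbation in the space of coefficients. A formal version of Jouanolou's trick then reduces compact spaces to affinoid ones.

## 2. Tools

In §§2–4, $k$ is nontrivially valued. We write $\mathbf B^d$ for the closed unit polydisc.

**Valued fields.** A *model* is an algebraically closed valued extension $\Omega$ of $k$, of any rank. Formulas have field variables, value variables and constants from $k$. We use quantifier elimination [HHM, §2.1]: in all models, any formula in field variables $a$ and value variables $t$ is equivalent to one Boolean combination of inequalities
$$|p(a)|\,t^I\le |q(a)|\,t^J,\qquad p,q\in k[a].$$
Hence all models satisfy the same sentences, and inclusions of models are elementary.

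A *large field* is a spherically complete model $K$ with $|K|=\mathbf R_{\ge0}$. Every complete extension of $k$ embeds in one. Every point of $\mathbf A^{1,\rm an}_K$ is a Gauss point $\eta_{a,r}$, with $a\in K$ and $r\ge0$.

**Semialgebraic sets.** We use the triangulation of real semialgebraic sets and functions [BCR, Ch. 9]. In particular, if $\psi\ge0$ is continuous and semialgebraic on a compact set, then $\{\psi=0\}\hookrightarrow\{\psi\le\varepsilon\}$ is a homotopy equivalence for small $\varepsilon$.

**The flow** [B90, §6.1]. On a relative closed polydisc of radius $(r,\dots,r)$, define $\varphi_t$ for $0\le t\le r$ by
$$|f(\varphi_tx)|=\max_I|\partial^{[I]}f(x)|\,t^{|I|},$$
where the $\partial^{[I]}$ are the divided derivatives along the fibres. The flow is jointly continuous, preserves fibres and commutes with base change. It satisfies $\varphi_t\varphi_{t'}=\varphi_{\max(t,t')}$, and $\varphi_r$ is the retraction onto the Gauss section. In one variable, $\varphi_t(\eta_{a,u})=\eta_{a,\max(u,t)}$. These facts also hold for trivially valued $k$.

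**Root spaces.** For a monic polynomial $Q(y)$ of degree $n$ over an affinoid space $B$, let $X_Q\to B$ be defined by $\prod_i(y-y_i)=Q(y)$. This map is finite free of degree $n!$. Its fibres are the $\mathfrak S_n$-orbits, so $X_Q/\mathfrak S_n=B$. Put $\Delta=\prod_{i\ne j}(y_i-y_j)$.

The next lemma is a form of the Hensel–Tougeron lemma.

**Lemma 1.** *Let $T$ be a strictly affinoid integral domain. Let $Q,Q^*\in T^\circ[y]$ be monic of degree $n$, and let $0\ne\delta\in\Delta T^\circ$, where $\Delta$ is attached to $Q$. If $Q^*-Q\in\delta^2T^{\circ\circ}[y]$, there is an equivariant homeomorphism $X_Q\to X_{Q^*}$ over $\mathcal M(T)$ of the form $y_i^*=y_i+\delta v_i$, with $|v_i|<1$.*

*Proof.* Put $A=\mathcal O(X_Q)$. Since $Q'(y_i)$ divides $\delta$ in $A^\circ$, we can write $Q^*(y_i+\delta v)=\delta Q'(y_i)F_i(v)$, with $F_i\in A^\circ[v]$ congruent to $v$ modulo $(v^2,A^{\circ\circ})$. Hensel's lemma gives a unique root $v_i\in A^{\circ\circ}$ of $F_i$.

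We have $y_i^*-y_j^*\in(y_i-y_j)(1+A^{\circ\circ})$. These elements are non-zero-divisors, so $Q^*=\prod(y-y_i^*)$. The resulting map is equivariant and preserves the stabilizers of geometric points. It is therefore bijective on geometric fibres, hence a homeomorphism. ∎

## 3. The universal family of covers of the line

Fix $n$ and $e$. For a vector $s=(s_{ij})$ of length $M=n(e+1)$, put
$$Q_s=y^n+\sum_{i<n,\ j\le e}s_{ij}z^jy^i .$$
Let $\Delta_s(z)$ be its discriminant, and let $C_s\subset\mathbf A^{n+1}$ be the curve $\prod(y-y_i)=Q_s$. It is finite flat over the $z$-line. By Bézout, its underlying reduced curve has degree at most $D=\max(n,e)^n$.

Let $\Omega$ be a model, $s\in\Omega^M$, $a\in\Omega$ and $r\in|\Omega|$. Let $\mathcal F(s,a,r)$ be the set of valuations $\Omega[C_s]\to|\Omega|$, possibly with kernel, that extend $\eta_{a,r}$. It is one $\mathfrak S_n$-orbit, and we denote its cardinality by $\nu(s,a,r)$. Over a large field it is the fibre of $C_s^{\rm an}$ above $\eta_{a,r}$.

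Lemmas 2 and 3 adapt arguments of [HL, Ch. 7].

**Lemma 2.** *Let $h$ range over tuples of polynomials in $z,y_1,\dots,y_n$ of fixed length and bounded degree. The following conditions are expressed by formulas, uniformly in the model and in the coefficients of $h$:*

1. *some $x\in\mathcal F(s,a,r)$ satisfies $|h(x)|=t$;*
2. *$\nu(s,a,r)=j$;*
3. *$|h|$ is injective on $\mathcal F(s,a,r)$.*

*Proof.* (1) Eliminate the quantifiers from "there are $y_i$ with $(z,y)\in C_s$ and $|h(z,y)|=t$". Evaluate the result at an element $z$ of a larger model that induces $\eta_{a,r}$. Each $|p(z)|$ becomes $\max_i|\partial^{[i]}p(a)|r^i$, which gives the formula.

(2) By (1), it suffices to separate any two points of a fibre by a polynomial of degree bounded in terms of $D$. For $r=0$, linear polynomials suffice.

Let $r>0$. A generic linear projection maps $(C_s)_{\rm red}$ birationally to a plane curve of degree at most $D$. Points on different components are separated by the equation of a component. So consider one component, of degree $D'\le D$ and genus $g\le D^2$.

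The multiplicative group of its function field is generated by functions of degree at most $g+1$. Indeed, suppose $f$ has larger degree. Choose a zero $p$ of $f$ and an effective divisor $A$ of degree $g+1$ contained in its polar divisor. Riemann–Roch gives $0\ne u\in L(A-p)$, and $f/u$ has smaller degree than $f$.

Let $V_N$ be the space of functions induced by polynomials of degree at most $N=3D^2+3$. Then $\dim V_N\ge D'N-D^2$. If $u$ has degree at most $g+1$, then $\dim(V_N+uV_N)\le D'N+g+2$. So $V_N\cap uV_N\ne0$, and $u$ is a quotient of elements of $V_N$. Thus a valuation is determined by its values on $V_N$.

(3) follows from (1) and (2). ∎

Call a closed ball $D(a,r)$ with $r>0$ **bad for $s$** if $\nu(s,a,r')>\nu(s,a,r)$ for all $r'>r$ close enough to $r$. By Lemma 2 this is expressed by a formula.

Over a large field, $r\mapsto\nu(s,a,r)$ is constant on the pieces of a finite partition into intervals, by quantifier elimination. It is lower semicontinuous, because the stabilizer of a point contains those of nearby points. So if a ball of positive radius is not bad, $\nu$ is unchanged when the radius increases slightly.

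**Lemma 3.** *Over a large field, each $s$ has at most $D^2+n!$ bad balls.*

*Proof.* Take $l$ bad balls, and let $\Theta\subset\mathbf P^{1,\rm an}$ be the union of the segments joining their Gauss points to $\infty$. Subdivide $\Theta$ so that these points are vertices and $\nu$ is constant on each open edge.

Let $\Gamma$ be the preimage of $\Theta$ in the smooth projective model of $(C_s)_{\rm red}$. Over an open edge, $\Gamma$ is a trivial covering. Each sheet has a limit at both ends, since the map is proper with finite fibres. So $\Gamma$ is a finite graph.

Each vertex of $\Theta$ other than $\infty$ has one upward edge. This edge has at least as many preimages as the vertex, and strictly more if the vertex is bad. At most $n!$ points lie over $\infty$. Hence
$$b_1(\Gamma)\ge\#\text{edges}-\#\text{vertices}\ge l-n!.$$
On the other hand, $b_1(\Gamma)$ is at most the sum of the genera of the components [B90, §4.3], which is at most $D^2$. ∎

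**Lemma 4.** *There is a nonzero polynomial $g\in k[s,z]$ such that, in every model and for every $s$, each bad ball contains a zero of $g(s,\cdot)$.*

*Proof.* Lemma 3 is a first-order statement, so it holds in every model. Given $s\in\Omega^M$, the algebraic closure of $k(s)$ is an elementary submodel of $\Omega$. The finitely many bad balls therefore have centres algebraic over $k(s)$. So some nonzero $g$ works for this $s$.

The condition "$g$ works for $s$" is a formula in $s$. By the compactness theorem, finitely many $g$ cover all cases. Take their product. ∎

The polynomial $g(s,\cdot)$ may vanish identically for special $s$. We now replace it by a monic one. Put $R=\mathcal O(\mathbf B^{d-1})$, and let $z$ be the last coordinate on $\mathbf B^d$.

**Proposition 5.** *Let $s\in(R^\circ)^M$. Let $P\in R^\circ[z]$ be monic of positive degree, and suppose that $|\Delta_s|\ge c|P|$ on $\mathbf B^d$ for some $c\in(0,1]$. Then there is a monic multiple $E\in R[z]$ of $P$ with the following property. For every large field $K$ and every $b\in\mathbf B^{d-1}(K)$, each ball $D(a,r)$ with $|a|\le1$ and $r<1$ that is bad for $s(b)$ contains a root of $E_b$.*

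*Proof.* Take $g$ from Lemma 4, and let $g_{\rm top}$ be its homogeneous part of highest degree in $s$. Choose $\epsilon\in k^\times$ with $|\epsilon|<c^2$, and an integer $m\ge2$ with $m>\deg_zg$.

Choose a finite extension $k'/k$ and a finite set $\mathcal W\subset(k'^\circ)^M$ whose reduction is a product of $M$ sets, each with more than $\deg g$ elements. Residue classes are Zariski dense, so we can arrange that $g_{\rm top}(w,\cdot)\neq0$ for all $w\in\mathcal W$. Put
$$G_w(z)=g\bigl(s+\epsilon P(z)^mw,\ z\bigr)\in(R\otimes k')[z].$$
Expand this in powers of $P^m$. The coefficients have degree less than $m$ in $z$, and the top one is a power of $\epsilon$ times $g_{\rm top}(w,z)$. So the leading coefficient of $G_w$ lies in $k'^\times$. Let $E$ be the monic scalar multiple of $P\prod_wN_{k'/k}(G_w)$.

Specialize at $b$, and let $D(a,r)$ be a bad ball as in the statement that contains no root of $P$. Then $|P|$ is constant on a slightly larger ball $D^+\subset\mathbf B^1_K$. For $v\in(K^\circ)^M$, put $s_v=s+\epsilon P(a)^mv$. On $D^+$, the coefficients of $Q_{s_v}-Q_s$ are smaller than $|\Delta_s|^2$. By Lemma 1, the two covers are homeomorphic over $D^+$. So $D(a,r)$ is bad for every $s_v$.

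Choose $\lambda\in K$ with $|\lambda|=r$. Let $g^*(v,u)$ be the polynomial $g(s_v,a+\lambda u)$, rescaled to have Gauss norm $1$. For every $v\in(K^\circ)^M$ it has a zero $u\in K^\circ$. Its reduction $\tilde g^*$ must therefore depend on $u$: otherwise any $v$ with $\tilde g^*(\tilde v)\ne0$ would give a contradiction. By the choice of $\mathcal W$, the polynomial $\tilde g^*(\tilde w,u)$ is nonconstant for some $w\in\mathcal W$.

Finally, $P(a+\lambda u)/P(a)$ reduces to $1$. Hence $G_w(a+\lambda u)$, after the same rescaling, reduces to $\tilde g^*(\tilde w,u)$. So $G_w$ has a root in $D(a,r)$. ∎

Let $\bar R$ be the integral closure of $R$ in an algebraic closure of its fraction field. The next statement is related to [HL, §6.4] and [D12].

**Proposition 6.** *Let $s\in R^M$ and $\alpha\in\bar R$. There is a finite tuple $h$ in $\bar R[z,y_1,\dots,y_n]$ with the following property. For every model $\Omega$, every $k$-homomorphism $\bar R\to\Omega$ and every $r\in|\Omega|$, the map $|h|$ is injective on $\mathcal F(s,\alpha,r)$.*

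*Proof.* By Lemma 2(3) and the compactness theorem, with constants for $r$ and for the elements of $\bar R$, it suffices to find $h$ for one homomorphism and one $r$. We then concatenate finitely many tuples.

The fraction field $\Omega_0$ of the image of $\bar R$ is a model. Since denominators can be cleared, it suffices to find $h$ with coefficients in $\Omega_0$. If $r\in|\Omega_0|$, choose $h$ separating the fibre over $\Omega_0$. It also works over $\Omega$, by Lemma 2(3).

Suppose $r\notin|\Omega_0|$, and put $Z=z-\alpha$. Let $F_0\subset F$ be the henselizations of $\Omega_0(Z)\subset\Omega(Z)$ for $\eta_{\alpha,r}$. The fibre is the set of primes of $\Omega_0[C_s]\otimes_{\Omega_0[z]}F$. Its restrictions to $\Omega_0[C_s]$ correspond to the primes of $\Omega_0[C_s]\otimes_{\Omega_0[z]}F_0$. So it suffices to prove that $F_0$ is separably closed in $F$.

Let $F_1\subset F$ be a finite separable extension of $F_0$, of degree $j$. The residue field of $F_0$ is that of $\Omega_0$, and its value group is $|\Omega_0^\times|\times r^{\mathbf Z}$. The stability theorem [K] says that a Gauss extension of an algebraically closed valued field is defectless. Hence $|F_1^\times|=|\Omega_0^\times|\times r^{\mathbf Z/j}$.

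After scaling by an element of $\Omega_0$, we find $u\in F_1$ with $|u^j/Z-1|<1$. Thus $Z$ is a $j$-th power in the graded reduction of $F$. Choose $\omega\in\Omega$ with $|\omega|^j=r$. The residue field of $F$ is the rational function field over that of $\Omega$ generated by the class of $Z/\omega^j$. This generator is a $j$-th power, so $j=1$. ∎

## 4. Retractions of affinoid spaces

Paths in the quotient of a Hausdorff space by a finite group can be lifted, with any prescribed initial point [Br, II.6.2]. We need a criterion for continuity in families.

**Lemma 7.** *Let a finite group $G$ act on a compact space $X$, with quotient map $p:X\to B$. Let $\Lambda:B\times[0,1]\to B$ be continuous, with $\Lambda_0=\mathrm{id}$. Suppose each $x$ is the initial point of a lift $\gamma_x$ of $\Lambda(p(x),\cdot)$ along which stabilizers are nondecreasing. Then $\gamma_x$ is the only lift starting at $x$, and $(x,t)\mapsto\gamma_x(t)$ is continuous.*

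*Proof.* Fix $x_0$ and $t_0$, and write $\gamma=\gamma_{x_0}$. Choose an open neighbourhood $U$ of $\gamma(t_0)$ that is stable under the stabilizer of $\gamma(t_0)$ and disjoint from its translates by all other elements. For $t\ge t_0$ close to $t_0$, the hypothesis shows that $\gamma(t)$ is the only point of its orbit in $U$. A lift that agrees with $\gamma$ at $t_0$ therefore agrees with it slightly afterwards. The set of agreement is closed, so uniqueness follows.

Suppose joint continuity fails at some $(x_0,t)$, and let $t_0$ be the infimum of such $t$. Take $U$ as above. There is an interval $J$, open in $[0,1]$ and containing $t_0$, such that for $x$ near $x_0$ the connected set $\gamma_x(J)$ lies in one translate of $U$.

This interval contains a time at which $x\mapsto\gamma_x(t)$ is continuous at $x_0$, namely $0$ or a time less than $t_0$. So for $x$ near $x_0$ the translate is $U$ itself. For $t\in J$ with $t\ge t_0$, every cluster value at $(x_0,t)$ lies in $\overline U\cap G\gamma(t)=\{\gamma(t)\}$. This contradicts the choice of $t_0$. ∎

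Let $G$ be a finite group acting on a compact space $X$, and let $\mathcal E$ be a finite set of continuous real functions on $X$. A **$(G,\mathcal E)$-retraction** is an equivariant strong deformation retraction $H$ of $X$ onto a subset $S$ such that:

* $H_1H_t=H_1$, and every function in $\mathcal E$ is preserved by $H$;
* $S$ is identified with a compact semialgebraic set on which the elements of $G$ and of $\mathcal E$ are semialgebraic.

Such a retraction descends to the quotient by a normal subgroup that fixes the functions in $\mathcal E$. To see that the quotient of $S$ is semialgebraic, embed $S$ in a linear representation by $x\mapsto(gx)_{g\in G}$ and apply generators of the subgroup's invariant polynomials.

A **normal cover** of $\mathbf B^d$ is a space $\mathcal M(A)$, where $A$ is the integral closure of $T=\mathcal O(\mathbf B^d)$ in a finite normal extension of $\operatorname{Frac}T$. The ring $A$ is finite over $T$ [BGR]. The automorphism group $G$ of the extension acts transitively on the geometric fibres.

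**Theorem 8.** *For every normal cover $X=\mathcal M(A)$ of $\mathbf B^d$ and every finite set $F\subset A$, there is a $(G,|F|)$-retraction of $X$.*

*Proof.* We use induction on $d$, the case $d=0$ being trivial. Purely inseparable extensions do not change the topological space. After raising the elements of $F$ to a power, we may therefore assume that the extension is Galois.

**Step 1: reduction to a root space.** Choose a finite $G$-stable set of distinct nonzero elements $y_1,\dots,y_n\in A^\circ$ that generates $A$ over $T$ and contains a scalar multiple of each nonzero element of $F$. Put $Q=\prod(y-y_i)\in T^\circ[y]$. Then $X$ is a closed subspace of $X_Q$, and $G\subset\mathfrak S_n$. Let $\mathcal E$ consist of all $|y_i|$ and $|y_i-y_j|$.

It suffices to construct an $(\mathfrak S_n,\mathcal E)$-retraction of $X_Q$, say onto $S$. Indeed, the translates of $X$ cover $X_Q$, and distinct translates are disjoint where $\Delta\ne0$. So $X^*=X\cap\{\Delta\neq0\}$ is open and closed in $X_Q\cap\{\Delta\ne0\}$, and the retraction preserves it. Since $A$ is a domain, $X^*$ is dense in $X$, so $X$ is preserved too. The set $S\cap X^*$ is a union of components of $S\cap\{\Delta\ne0\}$, and $S\cap X$ is its closure. Hence $S\cap X$ is semialgebraic.

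**Step 2: algebraization in one variable.** Let $\delta\in T^\circ$ be the product of the nonzero coefficients of
$$Q^\sharp=Q\cdot\prod_{i\ne j}(y-y_i+y_j).$$
It is a multiple of $\Delta\cdot Q(0)$. After an automorphism of $T$, Weierstrass preparation [BGR, §5.2] writes $\delta$ as a unit times a monic polynomial $P_0\in R^\circ[z]$. The unit has constant absolute value $c\le1$. Put $P=zP_0$.

Divide each coefficient of $Q$ by $P_0^2$ and approximate the quotient by an element of $R[z]$. This gives $Q_s\equiv Q$ modulo $\delta^2T^{\circ\circ}[y]$, for some $e$ and some $s\in(R^\circ)^M$. The homeomorphism of Lemma 1 preserves the functions in $\mathcal E$, because $y_i$ and $y_i-y_j$ divide $\delta$. We may therefore replace $X_Q$ by $X_{Q_s}$. We have $|\Delta_s|\ge c|P|$, and also:

> (∗) Over an open disc without roots of $P$, in a geometric fibre of $\mathbf B^d\to\mathbf B^{d-1}$, the functions in $\mathcal E$ take only finitely many values.

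Indeed, all coefficients of $Q^\sharp$ have constant absolute value on such a disc, so its Newton polygon is constant there.

**Step 3: a cover of the base.** Take $E$ from Proposition 5. Its roots $\alpha$ lie in $\bar R$, and $0$ is one of them. Apply Proposition 6 to each root and concatenate the resulting tuples into one tuple $h$.

Let $Y\to\mathbf B^{d-1}$ be a normal cover, with group $G'$, whose ring contains the roots $\alpha$ and the coefficients of $h$. Enlarge $h$ so that it contains all $y_i$, $y_i-y_j$ and $z-\alpha$, and is stable under $\mathfrak S_n\times G'$. Put
$$Z=X_{Q_s}\times_{\mathbf B^{d-1}}Y.$$
Then $Z/G'=X_{Q_s}$ and $Z/\mathfrak S_n=Y\times\mathbf B^1$. It suffices to construct an $(\mathfrak S_n\times G',\mathcal E)$-retraction of $Z$.

**Step 4: the fibrewise retraction.** On $Y\times\mathbf B^1$, put
$$\tau=\min_\alpha|z-\alpha|\le1,\qquad \Lambda_t(\xi)=\varphi_{\min(t,\tau(\xi))}(\xi).$$
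This homotopy is continuous and $G'$-equivariant. It preserves $\tau$ and satisfies $\Lambda_t\Lambda_{t'}=\Lambda_{\max(t,t')}$. Over a point $b\in Y(K)$, with $K$ large, it retracts $\mathbf B^1_K$ onto the tree
$$\Theta_b=\{\eta_{\alpha(b),r}:\ |\alpha(b)|\le1,\ 0\le r\le1\}.$$

Consider any lift to the fibre $Z_b$ of a trajectory of $\Lambda$. Until it stops, the trajectory passes through balls of radius less than $1$ that contain no root of $E_b$. Those of positive radius are not bad, by Proposition 5. At radius zero the discriminant is nonzero, so $\nu=n!$ there and nearby.

Thus $\nu$ is locally constant to the right along the trajectory. The stabilizer of the lift is then also locally constant to the right, since nearby stabilizers are subgroups of the same order. The set of times at which a given group element fixes the lift is closed. Hence stabilizers are nondecreasing along the lift.

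By Lemma 7, the lifts $\gamma_x$ in $Z_b$ are unique. They are therefore equivariant, compatible with enlarging $K$, and satisfy
$$\gamma_{\gamma_x(t)}(t')=\gamma_x(\max(t,t')).\tag{1}$$

Any two points of geometric fibres above the same point $x\in Z$ have a common preimage over a larger field, by amalgamation over $\mathcal H(x)$. So the lifts project to well-defined paths $\gamma_x$ in $Z$, which are equivariant and satisfy (1). These two properties imply that an element fixing $\gamma_x(t)$ fixes $\gamma_x(t')$ for all $t'\ge t$.

Lemma 7, now applied to $Z$, shows that $H^1_t(x)=\gamma_x(t)$ is continuous. It is an equivariant strong deformation retraction onto a compact set $\Sigma$. It satisfies $H^1_1H^1_t=H^1_1$, and it preserves $\mathcal E$ by (∗). The fibre of $\Sigma$ over the point underlying $b$ is the image of the set $\Sigma_b\subset Z_b$ of points above $\Theta_b$.

**Step 5: lifting a retraction of the base.** The functions $|z-\alpha|$ separate the points of $\Theta_b$. By Proposition 6, $|h|$ is then injective on $\Sigma_b$, and hence on its image in $\Sigma$. Since $\Sigma$ is compact,
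$$j=(\mathrm{pr}_Y,|h|):\Sigma\to Y\times\mathbf R_{\ge0}^l$$
is a closed embedding.

By Lemma 2(1), the condition $t\in|h|(\Sigma_b)$ is a formula in $t$ and in the values at $b$ of finitely many elements of $\mathcal O(Y)$. Quantifier elimination gives a finite tuple $u$ in $\mathcal O(Y)$ and a real semialgebraic set $\Pi$ such that
$$j(\Sigma)=\{(b,t):(|u(b)|,t)\in\Pi\}.$$

By induction, $Y$ has a $(G',|u|)$-retraction $H'$ onto some $S'$. The formula $H^2_\theta(b,t)=(H'_\theta(b),t)$ defines a strong deformation retraction of $\Sigma$ onto
$$\{(b,t)\in S'\times\mathbf R_{\ge0}^l:(|u(b)|,t)\in\Pi\},$$
which is compact and semialgebraic. The group permutes the coordinates of $t$, and the functions in $\mathcal E$ are among these coordinates. So $H^2$ is an $(\mathfrak S_n\times G',\mathcal E)$-retraction of $\Sigma$. Running $H^1$ and then $H^2$ gives the required retraction of $Z$. ∎

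**Proof of Theorem C.** Embed $X$ as a closed subspace of $\mathbf B^d$. Apply Theorem 8 to the trivial cover, with $F$ consisting of equations for $X$ and lifts of the $f_i$. The retraction restricts to $X$. Its image is a compact semialgebraic set, hence a finite polyhedron, on which the $|f_i|$ are semialgebraic. ∎

**Corollary 9.** *Every point $x$ of a strictly affinoid space has a contractible open neighbourhood.*

*Proof.* Let $S_0$ be a contractible open neighbourhood of $H_1(x)$ in the polyhedron. The open set $H_1^{-1}(S_0)$ is stable under $H$ and deformation retracts onto $S_0$. ∎

## 5. Compact spaces

From now on $k$ may be trivially valued.

**Proposition 10.** *For every compact $k$-analytic space $X$, there are a nontrivially valued complete extension $K/k$, a strictly $K$-affinoid space $W$ and a morphism $p:W\to X$ that is a homotopy equivalence over every subset of $X$. The map $p$ has a continuous section $\sigma$, which is a composite of Gauss sections.*

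*Proof.* For $r\notin|k^\times|^{\mathbf Q}$, let $k_r$ be the field $k\{r^{-1}T,rT^{-1}\}$. Then $X_{k_r}$ is the locus $|T|=r$ in the relative disc of radius $r$ over $X$. The flow preserves this locus and retracts it fibrewise onto the Gauss section. After finitely many such extensions, we may assume that $k$ is nontrivially valued and $X$ is strictly analytic.

Then $X$ has a quasi-compact admissible formal model $\mathfrak X$ ([B93, §1.6], [BL]). Fix $\pi\in k$ with $0<|\pi|<1$ and a finite affine open cover $(\mathfrak U_i)$ of $\mathfrak X$. Choose coherent open ideals $I_i$ whose supports are the complements of the $\mathfrak U_i$. Let $\mathfrak X'$ be the admissible blow-up of $\prod I_i$, and let $X_0$ be its reduction modulo $\pi$.

Each $I_i$ becomes invertible on $\mathfrak X'$. So the preimage $U_i\subset X_0$ of $\mathfrak U_i$ is the nonvanishing locus of a section $e_i$ of a line bundle. The blow-up also provides a line bundle on $X_0$ that is ample on every $U_i$. A section of one of its powers over $U_i$ extends to $X_0$ after multiplication by a power of $e_i$, and one more factor $e_i$ makes it vanish outside $U_i$. We thus obtain line bundles $L_1,\dots,L_N$ on $X_0$, with sections $s_j$ whose nonvanishing loci are affine and cover $X_0$.

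Following Jouanolou and Thomason [W, §4], put
$$W_0=\Bigl\{(t_j)\in\bigoplus L_j^{-1}:\ \sum s_jt_j=1\Bigr\}.$$
Zariski locally on $X_0$, this is an affine space of relative dimension $N-1$. The functions $s_jt_j$ generate the unit ideal and have affine nonvanishing loci, so $W_0$ is affine.

The obstructions to lifting the smooth morphism $W_0\to X_0$ modulo successive powers of $\pi$ lie in $H^2(W_0,T_{W_0/X_0})$ [I, §8.5], which is zero. We get a smooth morphism $\mathfrak W\to\mathfrak X'$ with $\mathfrak W$ affine. Lifting coordinates shows that it is, Zariski locally on $\mathfrak X'$, a formal affine space. Its generic fibre $W$ is strictly affinoid, and $X$ has a finite affinoid cover $(X_i)$ with $W|_{X_i}\cong X_i\times\mathbf B^{N-1}$.

An automorphism of a unit polydisc and its inverse are given by integral power series. So it is an isometry for the maximum norm, on points over every extension field. The flow sends a point to the Shilov point of the polydisc of radius $(t,\dots,t)$ around it, and is therefore independent of the trivialization. The flows glue over the finite closed cover $(X_i)$ to a fibrewise deformation retraction of $W$ onto its Gauss section. ∎

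**Proof of Theorem B.** Apply Theorem C to $W$ and the functions $p^*f_i$. Its proof gives a semialgebraic retract $S$ on which the $|p^*f_i|$ are semialgebraic. Take $\iota=p|_S$. ∎

## 6. Local contractibility

A point need not have an affinoid neighbourhood. We first find a contractible set inside one affinoid domain, and then thicken it.

**Lemma 11.** *Let $O$ be an open neighbourhood of a point $x$ in a $k$-analytic space. There are an affinoid domain $X_1\subset O$ and a contractible set $U_1\ni x$ that is open in $X_1$.*

*Proof.* Choose an affinoid domain $\mathcal M(A)\subset O$ containing $x$, and affinoid generators $T_j$ of $A$. Put $t_j=|T_j(x)|$.

Suppose first that $\mathcal H(x)$ is nontrivially valued. If $k$ is trivially valued, add a generator so that some $t_j\notin\{0,1\}$. Let $r$ be a maximal subfamily of the nonzero $t_j$ that is multiplicatively independent modulo $|k^\times|^{\mathbf Q}$. The field $k_r$ is nontrivially valued.

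Define $X_1$ by $|T_j|=t_j$ when $t_j\neq0$, and by $|T_j|\le r'_j$, with $r_j'\in|k_r^\times|$ small, when $t_j=0$. The chosen coordinates make $X_1$ a strictly $k_r$-affinoid space. Apply Corollary 9.

Suppose now that $\mathcal H(x)$ is trivially valued. Let $A_0=k[T_j(x)]_j\subset\mathcal H(x)$, with the trivial norm. By Noether normalization, some localization $A_0[1/u]$ is finite and radicial over a smooth integral $k$-algebra $A_1$. Give these algebras the trivial norm.

The space $V=\mathcal M(A_0[1/u])$ contains $x$. It is Zariski closed in the affinoid domain $X_2$ defined by $|u|=1$ (for a lift of $u$) and by $|T_j|\le1$ for those $j$ with $t_j=1$. It is homeomorphic to $\mathcal M(A_1)$, which is homotopy equivalent to its base change to $k_r=k((T))$, for $0<r<1$.

That base change is the generic fibre of a smooth formal scheme with irreducible special fibre. Such a space deformation retracts to a point [B99, Thm. 5.2], so $V$ is contractible. Let $f_i$ be equations for $V$ in $X_2$. By Theorem B, the tube $\{\max|f_i|\le\varepsilon\}$ is contractible for small $\varepsilon>0$. Take this tube as both $X_1$ and $U_1$. ∎

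For $\kappa>0$, write $|g|_\kappa=\max(|g|,\kappa)$. Call a real function on an affinoid space *elementary* if it has the form $\Psi(|g_1|_\kappa,\dots,|g_m|_\kappa)$, with the $g_i$ analytic and $\Psi$ semialgebraic, not necessarily continuous.

Call a function on a compact analytic space *tame* if it is continuous and is elementary on each member of a finite affinoid cover. A *tame set* is the zero set of a nonnegative tame function. Tame sets are stable under finite unions and intersections, and $\{\psi\le\varepsilon\}$ is a tame set whenever $\psi$ is tame.

**Lemma 12.** *Let $X$ be compact.*

1. *Every compact analytic domain in $X$ is a tame set.*
2. *If $\psi\ge0$ is tame and $A$ is a tame set, then $A\cap\{\psi=0\}\hookrightarrow A\cap\{\psi\le\varepsilon\}$ is a homotopy equivalence for small $\varepsilon$.*
3. *If $C$ and $V$ are tame sets and $C\cap V\hookrightarrow C$ is a homotopy equivalence, then so is $V\hookrightarrow C\cup V$.*

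*Proof.* Consider a rational domain $D=\{|g_j|\le r_j|g_0|\}$ in an affinoid space, where $r_0=1$ and the $g_j$ have no common zero. For small $\kappa$, the function
$$\max_j\bigl(|g_j|_\kappa/r_j\bigr)-|g_0|_\kappa$$
is continuous, elementary and nonnegative, and its zero set is $D$.

Every $f\in\mathcal O(D)$ can be approximated within less than $\kappa$ by some $g/g_0^N$, and then $|f|_\kappa=|g/g_0^N|_\kappa$. Since $|g_0|$ is bounded below on $D$, elementary functions on $D$ extend to elementary functions on the ambient affinoid space. By the Gerritzen–Grauert theorem [D03, Lemme 2.4], affinoid domains are finite unions of rational domains. Hence every tame function on an affinoid space is elementary, and (1) holds for affinoid spaces.

Tameness is preserved by pullback along morphisms. It is also preserved by pullback along the Gauss sections of Proposition 10. Indeed, over an affinoid piece of the base the function is elementary, and $|\sum a_IT^I|_\kappa$ pulls back to $\max(\kappa,\max_I|a_I|r^I)$, where only finitely many $I$ matter.

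Now take $p:W\to X$ and $\sigma$ from Proposition 10. If $V\subset X$ is a compact analytic domain, choose a tame $\psi\ge0$ on $W$ with zero set $p^{-1}(V)$. Then $\psi\circ\sigma$ proves (1).

Finitely many tame functions on $X$ pull back to elementary functions on $W$. Apply Theorem C to the analytic functions occurring in them. We obtain a map $S\to X$ along which the given functions are semialgebraic, and which is a homotopy equivalence over every set they define. This reduces (2) and (3) to compact semialgebraic sets, where they follow from triangulation. ∎

**Proof of Theorem A.** Every point has a compact analytic domain as a neighbourhood, so we may assume that $X$ is compact. Let $O$ be an open neighbourhood of $x$, and take $X_1$ and $U_1$ from Lemma 11.

Call a tame set $C\subset O$ *admissible* if $x\in C$, $C\cap X_1\subset U_1$, and $C\cap X_1\hookrightarrow C$ is a homotopy equivalence. Any compact analytic domain in $U_1$ containing $x$ is admissible.

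We claim that every admissible $C$ is contained, and null-homotopic, in the interior of another admissible set.

The compact set $C\cap X_1$ is null-homotopic in $U_1$. The homotopy has compact image, so it takes place in a compact analytic domain $V$ with $C\cap X_1\subset V\subset U_1$. Put $C'=C\cup V$. Then $C'\cap X_1=V$ and $C\cap V=C\cap X_1$, so $C'$ is admissible by Lemma 12(3). The set $C$ deforms into $C\cap X_1$, so it is null-homotopic in $C'$.

Write $C'=\{\psi=0\}$ with $\psi\ge0$ tame, and put $C''=\{\psi\le\varepsilon\}$. For small $\varepsilon>0$, compactness gives $C''\subset O$ and $C''\cap X_1\subset U_1$. Lemma 12(2), with $A=X$ and with $A=X_1$, shows that $C''$ is admissible. Its interior contains $C'$, which proves the claim.

Iterating, we obtain compact sets $C_0\subset C_1\subset\cdots$, each null-homotopic in the interior of the next. Their union $U$ is open, and $x\in U\subset O$. It is locally compact, Hausdorff and $\sigma$-compact, hence normal.

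Ancel and Edwards [AE, Thm. 1] prove that a normal space is contractible if it is a union of open sets $O_n$ such that $\overline{O_n}\subset O_{n+1}$ and $O_n$ is null-homotopic in $O_{n+1}$. Taking $O_n=\operatorname{int}C_n$ shows that $U$ is contractible. ∎
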